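\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,amsthm,enumitem}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand\phi\varphi
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\DeclareMathOperator\Var{Var}
\DeclareMathOperator\Cov{Cov}
\DeclareMathOperator\Tr{Tr}

\begin{document}

\title[Logarithmic delocalisation for all convex potentials]{Logarithmic delocalisation and sharpness for all convex height functions on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider integer-valued height functions on the square lattice, at zero slope, with an arbitrary convex symmetric nearest-neighbour potential. We prove that only two behaviours occur. Either the model is localised, its covariances decay exponentially, and a step has positive free energy per unit length; or the variance of $\phi(y)-\phi(x)$ is of order $\log|y-x|$, with a lower bound whose constant does not depend on the potential. Thus every delocalised model delocalises logarithmically. It follows also that the delocalised phase is closed, and that every parity potential is logarithmically delocalised. Earlier dichotomies of this kind required an FKG inequality for the absolute value of the height. We use no such inequality. Instead we study the steps which wind around a torus, by combining cluster swapping with reflection positivity.
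\end{abstract}

\maketitle

\section{Introduction}

An integer-valued height function in two dimensions is expected to behave in one of two ways. It may be \emph{localised}, with bounded fluctuations, exponentially decaying correlations, and steps whose cost is proportional to their length. Otherwise it should resemble the Gaussian free field. In~\cite{L22}, Lammers records the conjecture that every delocalised model with a convex nearest-neighbour potential has this scaling limit, and singles out one consequence: if the variance of $\phi(y)-\phi(x)$ is unbounded, then it grows logarithmically. The percolation arguments which prove delocalisation~\cite{S05,CPST,L22} give no rate of growth. We prove this consequence on the square lattice for every convex symmetric potential, together with the expected description of the localised phase.

Logarithmic growth was previously known for particular families. At high temperature it goes back to Fr\"ohlich and Spencer~\cite{FS}, whose method now covers the potentials $\beta|a|^p$ with $p\leq2$~\cite{OS}. It is known for square ice, for a range of six-vertex models, and for $1$-Lipschitz functions on certain lattices~\cite{DHLRR,DKMO,GM,K}. Gaussian scaling limits have been obtained for the discrete Gaussian model~\cite{BPR,OAI1} and for a range of six-vertex models~\cite{DKLM}. The closest earlier result is the dichotomy of Lammers~\cite{L23}. It gives either exponential decay or a universal logarithmic lower bound for \emph{super-Gaussian} potentials, whose second difference is finite and non-increasing on the nonnegative integers, and for their convolutions. This restriction supplies the FKG inequality for $|\phi|$~\cite{LO}, on which the Russo--Seymour--Welsh arguments rest. To our knowledge no dichotomy was known for $\beta|a|^p$ with $p>2$, or for uniformly random $K$-Lipschitz functions with $K\geq2$.

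Our proof compares no boundary conditions and estimates no crossing probabilities. It follows a single number: the relative weight $r_L$ of the configurations in which one step winds around a torus of side $L$. If $r_L$ ever falls below an absolute constant, then it decays exponentially and the model is localised. If it never does, then the height fluctuates on every scale. The cluster swapping of Sheffield~\cite{S05} is used in both halves of the argument.

\section{Main results}

We write $|\cdot|$ for the supremum norm and $\|\cdot\|$ for the Euclidean norm on $\R^2$. The first definition covers ordinary potentials and parity potentials at once.

\begin{definition}[potentials, height functions]
Fix $\kappa\in\{0,\frac12\}$. A \emph{potential} is a convex symmetric function $V:\Z+\kappa\to\R\cup\{\infty\}$ which is finite at two or more points, and for which $w:=e^{-V}$ is summable. We normalise $w(\kappa)=1$. A \emph{height function} is a function $\phi$ on $\Z^2$ with $\phi(x)\in\Z+\kappa(x_1+x_2)$. Its \emph{gradient} is the family of its increments along edges. Gibbs measures and gradient Gibbs measures refer to the Hamiltonian $\sum_{xy}V(\phi(y)-\phi(x))$.
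\end{definition}

The case $\kappa=0$ is that of a general convex symmetric potential on $\Z$. If $\kappa=\frac12$, then $2\phi$ is the height function of a \emph{parity potential} in the sense of~\cite{L22}. The temperature is absorbed into $V$.

\begin{definition}[tori, monodromy]
An \emph{even lattice} is a full-rank sublattice $\Gamma$ of $\{x\in\Z^2:x_1+x_2\in2\Z\}$. A function $\phi$ has \emph{monodromy} $k\in\operatorname{Hom}(\Gamma,\Z)$ if $\phi(x+\gamma)=\phi(x)+k(\gamma)$ for all $x\in\Z^2$ and $\gamma\in\Gamma$. Set
\[
Z_\Gamma(k):=\sum_\phi\prod_{xy}w(\phi(y)-\phi(x)),\qquad Z_\Gamma:=\sum_kZ_\Gamma(k).
\]
Here $\phi$ runs over the height functions with monodromy $k$, up to additive constants, and $xy$ over the edges of the torus $\Z^2/\Gamma$. The corresponding probability measures on gradients are $\P_\Gamma^k$ and $\P_\Gamma$.
\end{definition}

Given a basis of $\Gamma$, we identify $k$ with the pair $(k_1,k_2)$ of its values on the basis. The letters $L$ and $M$ always denote even integers which are at least $4$. For $\Gamma=L\Z\times M\Z$ we write $Z_{L,M}$ for $Z_\Gamma$, and if $M=L$ we write $\P_L$ for $\P_\Gamma$.

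\begin{definition}[periodic states, step weight]
A \emph{periodic state} is a subsequential local limit $\mu$ of $\P_L$ as $L\to\infty$. The \emph{step weight} is
\[
r_L:=Z_{L,L}(1,0)/Z_{L,L}(0,0).
\]
\end{definition}

Periodic states exist by Lemma~\ref{lem:moments}, and they are shift-invariant gradient Gibbs measures. For $\kappa=0$ there is just one, namely Sheffield's gradient phase of zero slope; see Subsection~\ref{subsec:interpretation}.

\begin{theorem}[dichotomy]\label{thm:main}
There are absolute constants $r_*,c_*>0$ such that the following holds for every potential $V$ and every periodic state $\mu$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{Localised phase.} Suppose that $r_L<r_*$ for some $L$. Then $\kappa=0$, and $\mu$ is the gradient of a shift-invariant Gibbs measure $\nu$ with square-integrable heights. There are $m,C>0$ such that
\[
|\Cov_\nu(\phi(x),\phi(y))|\leq Ce^{-m|y-x|}\qquad\text{for all $x,y\in\Z^2$},
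\]
and such that $Z_{L,L}(k)\leq e^{-mL|k|}Z_{L,L}(0)$ for all $k$ and all large $L$.
\item \textup{Delocalised phase.} Suppose that $r_L\geq r_*$ for all $L$. Then there is $C=C(V)$ such that
\begin{equation}\label{eq:log}
c_*\log|y-x|\leq\Var_\mu(\phi(y)-\phi(x))\leq C\log|y-x|\qquad\text{for $|y-x|\geq2$}.
\end{equation}
Moreover, for every finitely supported $f:\Z^2\to\R$ with zero sum,
\begin{equation}\label{eq:gff}
\Var_\mu\Big(\sum_xf(x)\phi(x)\Big)\geq c_*\int_{[-1,1]^2}\frac{|\hat f(u)|^2}{\|u\|^2}\,du,
\qquad \hat f(u):=\sum_xf(x)e^{-iu\cdot x}.
\end{equation}
\end{enumerate}
\end{theorem}

The last estimate in (a) says that the step free energy is positive, so that the surface tension has a corner at zero slope. In (b) a step has bounded cost, whatever its length. Inequality~\eqref{eq:gff} says that on large scales the covariance dominates a fixed multiple of that of the Gaussian free field. The following corollary is immediate.

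\begin{corollary}[logarithmic delocalisation]
The bounds~\eqref{eq:log} and~\eqref{eq:gff} hold in each of the following cases:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the variance of $\phi(y)-\phi(x)$ is unbounded in some periodic state;
\item there is no shift-invariant Gibbs measure, which is the notion of delocalisation in the theorems of~\cite{L22};
\item $\kappa=\frac12$, that is, for every parity potential.
\end{enumerate}
\end{corollary}

Each $r_L$ is a continuous function of $w\in\ell^1$, and so the hypothesis of (a) is an open condition. This gives a second corollary.

\begin{corollary}[delocalisation at transition points]
The set of delocalised potentials is closed under $\ell^1$ convergence of $e^{-V}$. In particular, for any potential $V$, the set of $\beta$ for which $\beta V$ satisfies~\eqref{eq:log} is closed in $(0,\infty)$.
\end{corollary}

\section{Proof strategy}

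Both parts of the theorem rest on a comparison between a torus and its double covers.

\begin{enumerate}
\item Take two independent height functions on a torus. If no cluster of their difference winds around the torus, then cluster swapping turns the pair into one height function on a double cover. If there are winding clusters at every level, then planarity lets us reflect the difference along two winding curves, which changes its monodromy. Hence two copies can be glued unless the monodromy fluctuates.
\item Suppose that $r_L$ is small. The first step then shows that one eigenvalue dominates the transfer matrix. Doubling the torus in one direction therefore squares the weight of the steps which run in that direction, and multiplies the weight of the other steps by a constant. Doubling in both directions gives $r_{2L}\leq Cr_L^2$. Iteration yields a spectral gap, and then part (a).
\end{enumerate}
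Now suppose that $r_L$ is never small. The monodromy then fluctuates on every torus. The difficulty is that these fluctuations might come from a few straight steps, which would be invisible in the local limit.
\begin{enumerate}[resume]
\item Reflection positivity shows that each Fourier mode of the gradient along a coordinate axis fluctuates at least as much as the monodromy. This concerns only a line of frequencies, and we need a cone.
\item Diagonal reflections would provide the cone, but a square torus is not reflection positive across its diagonals. We show that the error is controlled by a ratio of two torus partition functions. A second swapping argument, valid in both phases, bounds this ratio by $e^{C\sqrt L}$.
\item Applying difference operators of order proportional to $L$ along both diagonals gains an exponentially small factor, which absorbs this error. The lower bound then spreads to the cone, and part (b) follows.
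\end{enumerate}

\section{Discussion}

\subsection{Interpretation of the conditions in the main result}\label{subsec:interpretation}
A periodic state has finite specific energy, and by either part of Theorem~\ref{thm:main} its ergodic components have zero slope. For $\kappa=0$, Sheffield's variational principle and uniqueness theorem~\cite[Theorem~9.1.1]{S05} therefore identify it as the unique gradient phase of zero slope. We do not use this identification in the proofs.

That $c_*$ is absolute reflects the integrality of the heights. Along a family of potentials, the coefficient of the logarithm cannot decrease continuously to zero. This is a qualitative form of the jump predicted by Kosterlitz--Thouless theory.

\subsection{Improving the conditions in the main result}
The swapping arguments use convexity and planarity. The spectral arguments use the axial and diagonal mirrors of the square lattice. We do not treat graphs with fewer symmetries, or nonzero slopes. We also do not prove convergence to the Gaussian free field, although~\eqref{eq:gff} rules out a vanishing limit covariance in the delocalised phase. The constants $r_*$ and $c_*$ are not optimised.

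\subsection{Relation to other works on height functions}
Exponential decay, a universal logarithmic lower bound, and closedness of the delocalised phase were first obtained together in~\cite{L23}, for super-Gaussian potentials with zero boundary conditions. Our statements are modelled on those, but the proofs are unrelated. Durand and Lammers~\cite{DL} identified the corner of the surface tension with the mass, for the height function dual to the XY model.

The edge variables of Subsection~\ref{subsec:swap} are a version of those in~\cite{S05}; similar reflections were used by Cohen-Alloro and Peled~\cite{CP}. What is new is their use to count configurations of different monodromy. Spectral representations of the gradient covariance are central to~\cite{DKLM}.

\subsection{Relation to general spin models}
The idea of doubling a torus in two directions in turn, while tracking the \emph{purity} $\Tr T^{2L}/(\Tr T^L)^2$ of a transfer matrix, comes from the recent work on the Haldane gap~\cite{OAI2}; see also~\cite{G}. There the initial estimate is a finite computation, whereas here it is deduced from the rarity of steps. Writing a purity as the expectation of a swap of two replicas is standard in physics~\cite{HGKM}. Diagonal transfer matrices and the monotonicity of Fourier modes are familiar for Ising-type models; see~\cite{ADC}.

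\section{Proof of the main results}

Subsection~\ref{subsec:concave} collects consequences of log-concavity, and Subsection~\ref{subsec:swap} carries out the first step of the strategy. Subsection~\ref{subsec:smooth} proves part (a). Subsection~\ref{subsec:tori} compares two tori, and Subsection~\ref{subsec:rough} proves part (b). Constants $C$ and $\delta>0$ may depend on $V$, unless they are called absolute.

\subsection{Log-concavity and moments}\label{subsec:concave}
We quote one result, the discrete Pr\'ekopa--Leindler inequality of Klartag and Lehec.

\begin{theorem}[{\cite[Theorem~1.4]{KL}, \cite[Theorem~1.2]{HKS}}]\label{thm:KL}
If $f_1,\dots,f_4:\Z^n\to[0,\infty)$ satisfy $f_1(a)f_2(b)\leq f_3(\lfloor\frac{a+b}2\rfloor)f_4(\lceil\frac{a+b}2\rceil)$ for all $a,b\in\Z^n$, then $(\sum f_1)(\sum f_2)\leq(\sum f_3)(\sum f_4)$.
\end{theorem}

Write $g(k):=\log(Z_\Gamma(0)/Z_\Gamma(k))$. Note that $Z_\Gamma(0)\geq1$, since there is a periodic height function with increments $\pm\kappa$. Symmetry of $V$ gives $g(-k)=g(k)$.

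\begin{lemma}\label{lem:concave}
Let $\Gamma$ be an even lattice.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $Z_\Gamma(k+j)Z_\Gamma(k-j)\leq Z_\Gamma(k)^2$. In particular $g\geq0$.
\item Under $\P_\Gamma^k$, the increment along each edge has a log-concave law.
\item Suppose that $\Gamma$ has an orthogonal basis along the axes or along the diagonals. Then $g(k)\geq\max\{g(k_1,0),g(0,k_2)\}$, and both $g(n,0)/n$ and $g(0,n)/n$ are non-decreasing in $n\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi$ and $\psi$ have monodromies $k+j$ and $k-j$, and vanish at the origin. Round $(\phi+\psi)/2$ down and up, at each $x$, to $\Z+\kappa(x_1+x_2)$. This gives two height functions with monodromy $k$. On each edge their increments differ by at most one, and have the same sum as those of $\phi$ and $\psi$. By convexity, the product of the weights has not decreased. Theorem~\ref{thm:KL}, applied to the heights in a fundamental domain, gives (i). Taking $j=0$ and also fixing the heights at a neighbour of the origin gives (ii).

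In (iii), reflection gives $g(k_1,k_2)=g(k_1,-k_2)$, and so the first claim follows from (i). For the second, it suffices by (i) to check that $g$ is finite on an interval of each axis. Extend $k$ to a linear function on $\R^2$. Then $Z_\Gamma(k)>0$ exactly when both its partial derivatives lie in the convex hull of the support of $w$. This condition is necessary by averaging, and sufficient by rounding the linear function down.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $\Gamma$ be an even lattice of index $N$, and let $\eta$ be the increment along an edge. Then $\E_\Gamma\,\eta^4\leq C$. If $Z_\Gamma(k)\geq e^{-N}$, then $\P_\Gamma^k(|\eta|\geq t)\leq Ce^{-t/C}$. The constant depends only on $V$.
\end{lemma}

\begin{proof}
Let $Y$ be the average absolute increment over the $2N$ edges. Since $w$ is log-concave and summable, it has exponential tails. Dropping the constraint that the increments form a gradient gives
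\[
Z_\Gamma\,\E_\Gamma e^{2\delta NY}\leq\Big(\sum_aw(a)e^{\delta|a|}\Big)^{2N}\leq e^{CN}.
\]
Thus the moments of $Y$ are uniformly bounded under $\P_\Gamma$, and under $\P^k_\Gamma$ when $Z_\Gamma(k)\geq e^{-N}$. Translation invariance gives $\E^k_\Gamma|\eta|\leq2\E_\Gamma^kY$. A log-concave law on $\Z+\kappa$ with first absolute moment $a$ has tails at most $Ce^{-t/(C(1+a))}$. This proves the second claim. It also gives $\E_\Gamma^k\eta^4\leq C\E^k_\Gamma(1+Y)^4$ for every $k$, and we average over $k$.
\end{proof}

\subsection{Cluster swapping and double covers}\label{subsec:swap}
For integers $s$ and $d$, put $u_s(d):=w(\frac{s+d}2)w(\frac{s-d}2)$, where $w=0$ outside $\Z+\kappa$. By convexity, $u_s$ is even and non-increasing in $|d|$ on each parity class. Hence
\begin{equation}\label{eq:layer}
u_s(d)=\sum_{K\geq|d|,\ K\equiv d\ (2)}\omega(s,K),\qquad\omega(s,K):=u_s(K)-u_s(K+2)\geq0.
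\end{equation}

Fix an even lattice $\Gamma$ and a monodromy $k$. An \emph{environment} $\mathcal E=(s,K)$ consists of the gradient $s$ of an integer-valued function with monodromy $2k$, and of $\Gamma$-periodic integers $K_{xy}\geq0$ on the edges. Its weight $\omega(\mathcal E)$ is the product of $\omega(s_{xy},K_{xy})$ over the edges of the torus. Call $D:\Z^2\to\Z$ \emph{compatible} if, on every edge,
\[
|D(y)-D(x)|\leq K_{xy},\qquad D(y)-D(x)\equiv K_{xy}\pmod2.
\]
Let $N_{\mathcal E}(2j)$ count the compatible functions with monodromy $2j$, up to additive constants. Describing a pair $(\phi,\psi)$ by $s=\nabla(\phi+\psi)$ and $D=\phi-\psi$, we get from~\eqref{eq:layer} that
\begin{equation}\label{eq:pair}
Z_\Gamma(k+j)Z_\Gamma(k-j)=\sum\nolimits_{\mathcal E}\omega(\mathcal E)N_{\mathcal E}(2j).
\end{equation}

Let $\Gamma'\subset\Gamma$ have index two, and let $\chi:\Gamma\to\{\pm1\}$ be the character with kernel $\Gamma'$. Call $D'$ \emph{twisted} if $D'(x+\gamma)=\chi(\gamma)D'(x)$ for all $\gamma\in\Gamma$, and let $N'_{\mathcal E}$ count the compatible twisted functions. If $\omega(\mathcal E)>0$, then for each of them $(s+\nabla D')/2$ is a gradient on $\Z^2/\Gamma'$ with monodromy $k|_{\Gamma'}$. Its weight is the product of $u_{s}(\nabla D')$ over the edges of $\Z^2/\Gamma$. It determines $s$ and $\nabla D'$, as the sum and difference over the two sheets, and a twisted function is determined by its gradient. Therefore
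\begin{equation}\label{eq:twist}
Z_{\Gamma'}(k|_{\Gamma'})\geq\sum\nolimits_{\mathcal E}\omega(\mathcal E)N'_{\mathcal E}.
\end{equation}

For a compatible $D$ and $c\in\Z$, let $U_c^\pm(D)$ be the spanning subgraph formed by the edges with
\[
\pm(D(x)+D(y)-2c)>K_{xy}.
\]
Both endpoints of an edge of $U_c^\pm(D)$ satisfy $\pm(D-c)>0$. The graph $U_c^+$ decreases with $c$, and $U_c^-$ increases. An edge in neither graph is called \emph{$c$-cut}. Such an edge remains compatible and $c$-cut when $D$ is replaced by $2c-D$ at one or both endpoints.

We shall reflect along curves on a cylinder $\Z^2/\Z\gamma$, where $\gamma\in\Gamma$ is primitive. Call its two ends left and right. A \emph{ring} is a simple cycle which separates the ends. The \emph{hull} of a set of vertices consists of the vertices from which every path to the right end meets that set.

\begin{lemma}\label{lem:hull}
Let $D$ be compatible on the cylinder. Let $\alpha$ be a ring in $U_c^+(D)$, and let $\alpha'$ be a ring to its right on which $D\leq c$. Let $A$ be the hull of the component of $\alpha$ in $U_c^+(D)$, and let $Q$ be the set of vertices on or between the two rings.
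\begin{enumerate}[label=\textup{(\roman*)}]
\item $A$ contains every vertex on or left of $\alpha$, and none on or right of $\alpha'$.
\item Every edge leaving $A$ is $c$-cut and has both endpoints in $Q$.
\item If $D'=D$ on $Q\cap A$ and $D'=2c-D$ on $Q\setminus A$, then $A$ is also the hull of the component of $\alpha$ in $U_c^+(D')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The component contains $\alpha$ and avoids $\alpha'$. This gives (i), and the statement about endpoints in (ii). If $x\in A$ is adjacent to $y\notin A$, then $x$ lies in the component and $y$ does not. Thus $xy\notin U_c^+(D)$, and also $xy\notin U_c^-(D)$ because $D(x)>c$.

The hull depends only on the vertices joined to $\alpha$ by paths of $U_c^+$ whose vertices lie on or right of $\alpha$. The edges leaving $A$ are $c$-cut for both $D$ and $D'$. For both functions, such paths therefore stay in $Q\cap A$, where the two agree. This proves (iii).
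\end{proof}

The next inequality is the main combinatorial step.

\begin{lemma}\label{lem:cover}
For every even lattice $\Gamma$ with a given basis, every sublattice $\Gamma'$ of index two, and every $k$,
\[
Z_{\Gamma'}(k|_{\Gamma'})\geq Z_\Gamma(k)^2-\sum_{j\neq0}2|j|\,Z_\Gamma(k+j)Z_\Gamma(k-j).
\]
\end{lemma}

\begin{proof}
Fix an environment. Call a periodic compatible $D$ \emph{flat} if, for some $c$, neither $U_c^+(D)$ nor $U_c^-(D)$ contains a non-contractible cycle of the torus. We count up to additive constants. By~\eqref{eq:pair} and~\eqref{eq:twist}, it suffices to show that there are at most $N'_{\mathcal E}$ flat functions, and at most $\sum_{j\neq0}2|j|N_{\mathcal E}(2j)$ other periodic ones.

\emph{Flat functions.} Choose the additive constant so that $c=0$. In the plane, the components of $U_0^+(D)\cup U_0^-(D)$ are finite, and so $\Gamma$ acts freely on them. By a rule depending only on the partition into components, give each component a sign, so that translation by $\gamma$ multiplies signs by $\chi(\gamma)$. Multiplying $D$ by these signs gives a compatible twisted function with the same partition. We can recover $D$ from it, which proves the first bound.

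\emph{Other functions.} Choose the additive constant so that $0$ is the largest $c$ for which $U_c^-(D)$ has no non-contractible cycle. Let $R$ be the smallest $c$ for which $U_c^+(D)$ has none. Since $D$ is not flat, $R\geq1$. Pick non-contractible simple cycles in $U_{R-1}^+(D)$ and in $U_1^-(D)$. We have $D\geq R$ on the first and $D\leq0$ on the second. They are therefore disjoint, and have the same primitive class $\pm\gamma\in\Gamma$.

Complete $\gamma$ to a basis $(\gamma,\tau)$ of $\Gamma$, and orient the cylinder $\Z^2/\Z\gamma$ so that $\tau$ points right. The two cycles lift to alternating rings $(\alpha_i)_{i\in\Z}$, ordered from left to right, with $\alpha_{i+2}=\alpha_i+\tau$. Let the even rings be the lifts of the first cycle. Put $D_i:=D$ for even $i$, and $D_i:=R-D$ for odd $i$. Then for every $i$,
\[
\alpha_i\subset U_0^+(D_i),\qquad D_i\leq0\text{ on }\alpha_{i+1},\qquad U_R^+(D_i)\text{ contains no ring}.
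\]
Let $A_i$ be the hull of the component of $\alpha_i$ in $U_0^+(D_i)$. By Lemma~\ref{lem:hull}, these sets increase with $i$, and an edge leaving $A_i$ goes from $A_i\setminus A_{i-1}$ to $A_{i+1}\setminus A_i$. Define
\[
D':=D_i-iR\qquad\text{on }A_i\setminus A_{i-1}.
\]
On $A_{i+1}\setminus A_i$ this equals $-D_i-iR$. Hence $D'$ is compatible, and the edges leaving $A_i$ are $(-iR)$-cut for $D'$. Its monodromy is $2j$, where $j(\gamma)=0$ and $j(\tau)=-R$. Note that $j$ determines $R$ and the oriented cylinder, and that $R\leq|j|$.

We claim that $A_i$ is the hull of the union of those components of $U^+_{-iR}(D')$ which contain a ring. By Lemma~\ref{lem:hull}(iii), one such component has hull $A_i$, so it suffices to show that they all lie in $A_i$. The graph $U^+_{-iR}(D')$ contains no edge leaving $A_l$ for $l\geq i$. A component which is not inside $A_i$ thus lies inside $A_l\setminus A_{l-1}$ for some $l>i$. There the graph coincides with $U^+_{(l-i)R}(D_l)\subset U_R^+(D_l)$, which contains no ring. This proves the claim.

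It follows that $D'$ determines the sets $A_i$, and hence $D$, by a rule which commutes with translation by $\tau$. Adding $2R$ to $D'$ amounts to such a translation, and $D$ is periodic. So at most $2R\leq2|j|$ functions $D$ give the same $D'$ up to an additive constant. This proves the second bound.
\end{proof}

\subsection{Proof of exponential decay in the localised phase}\label{subsec:smooth}
Consider tori of height $M$. The state of a column is the vector $\xi$ of its $M$ vertical increments. Write $w(\xi):=\prod_yw(\xi_y)$, and define
\[
T(\theta)(\xi,\xi'):=\sqrt{w(\xi)w(\xi')}\sum\nolimits_\zeta w(\zeta)e^{i\theta\zeta_0}.
\]
The sum runs over the horizontal increments $\zeta$ with $\zeta_{y+1}-\zeta_y=\xi'_y-\xi_y$ for all $y\in\Z/M\Z$. This matrix is Hermitian because $w$ is even, and it is of trace class because its entries are summable. It splits into blocks $T_{k_2}(\theta)$ according to the value of $k_2=\sum_y\xi_y$, and
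\begin{equation}\label{eq:trace}
\Tr T_{k_2}(\theta)^L=\sum\nolimits_{k_1}Z_{L,M}(k_1,k_2)e^{ik_1\theta}.
\end{equation}

Put $z_{L,M}(k):=Z_{L,M}(k)/Z_{L,M}(0)$ and $r:=\max\{z_{L,M}(1,0),z_{L,M}(0,1)\}$. Lemma~\ref{lem:concave}(iii) gives
\begin{equation}\label{eq:geometric}
z_{L,M}(k)\leq r^{|k|}.
\end{equation}
In this subsection all implied constants are absolute.

\begin{lemma}\label{lem:double}
If $r$ is smaller than an absolute constant, then for every even $L'\in[2L,4L]$,
\[
z_{L',M}(1,0)\leq4z_{L,M}(1,0)+O(r^2),\qquad z_{L',M}(0,1)=O(r^2).
\]
\end{lemma}

\begin{proof}
Let $t:=L'/L$ and $Z_0:=Z_{L,M}(0)$, and write $\langle\cdot\rangle$ for the average over $\theta\in[0,2\pi]$. Let $p_1(\theta)\geq p_2(\theta)\geq\dots\geq0$ be the eigenvalues of $T_0(\theta)^L/Z_0$. By~\eqref{eq:trace} and~\eqref{eq:geometric},
\[
\Phi(\theta):=\sum\nolimits_ip_i(\theta)=1+2z_{L,M}(1,0)\cos\theta+O(r^2).
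\]
Thus $\langle\Phi^2\rangle=1+O(r^2)$. On the other hand, Lemma~\ref{lem:cover} gives
\begin{equation}\label{eq:purity}
\big\langle\textstyle\sum_ip_i^2\big\rangle=Z_{2L,M}(0)/Z_0^2\geq1-O(r^2).
\end{equation}
Since $\Phi^2-\sum_ip_i^2\geq\Phi(\Phi-p_1)\geq0$ and $\frac12\leq\Phi\leq2$, we get $\langle\Phi-p_1\rangle=O(r^2)$. Now $p_1^t\leq\sum_ip_i^t\leq\Phi^t$, and so
\[
Z_{L',M}(k_1,0)/Z_0^t=\big\langle e^{-ik_1\theta}\textstyle\sum_ip_i^t\big\rangle=\langle e^{-ik_1\theta}\Phi^t\rangle+O(r^2).
\]
The right side is $1+O(r^2)$ for $k_1=0$, and $t\,z_{L,M}(1,0)+O(r^2)$ for $k_1=1$. This proves the first estimate. For the second, $T_1(\theta)^L/Z_0$ is positive semidefinite, and its trace is $O(r)$ by~\eqref{eq:trace} and~\eqref{eq:geometric}. Hence $Z_{L',M}(0,1)/Z_0^t=O(r^t)=O(r^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Apply Lemma~\ref{lem:double} to a square torus, first horizontally and then vertically. The pair $(z(1,0),z(0,1))$ becomes $(O(r_L),O(r_L^2))$, and then $(O(r_L^2),O(r_L^2))$. So there are absolute constants $C_1\geq2$ and $0<r_*\leq1/(2C_1)$ such that
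\[
r_L<r_*\quad\implies\quad r_{L'}\leq C_1r_L^2\quad\text{for every even }L'\in[2L,4L].
\]
This fixes $r_*$. If $r_{L_0}<r_*$, then induction gives $C_1r_L\leq2^{-2^n}$ for $L\in[2^nL_0,2^{n+1}L_0]$ and $n\geq1$. Thus $r_L\leq e^{-mL}$ for some $m>0$ and all large $L$. With~\eqref{eq:geometric}, this is the required bound on $Z_{L,L}(k)$.

\emph{Mixing.} Let $M=L$, $T:=T(0)$, and $Z:=Z_{L,L}=\Tr T^L$. Then $Z=(1+O(r_L))Z_{L,L}(0)$, and~\eqref{eq:purity} gives $\Tr T^{2L}\geq(1-O(r_L))Z^2$. Since $T$ has nonnegative entries, its norm $\lambda_0$ is an eigenvalue, with a nonnegative unit eigenvector $v$. From $\lambda_0^LZ\geq\Tr T^{2L}$ we obtain
\[
\lambda_0^L=(1-O(r_L))Z,\qquad\sum\nolimits_{a\neq0}\lambda_a^L=O(r_L)Z.
\]
In particular, all other eigenvalues satisfy $|\lambda_a|\leq e^{-m/2}\lambda_0$ when $L$ is large.

Let $F$ be a function of the gradient in a vertical strip of width $L/2$, with $|F|\leq1$. Let $\mathsf F$ be the matrix $T^{L/2}$ with the factor $F$ inserted. Its Hilbert--Schmidt norm is at most $\sqrt Z$, and so
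\[
\E_LF=\Tr(\mathsf FT^{L/2})/Z=\lambda_0^{-L/2}(v,\mathsf Fv)+O(\sqrt{r_L}).
\]
The main term is the expectation of $F$ on the infinite cylinder, where the columns form the stationary Markov chain with kernel $T(\xi,\xi')v(\xi')/(\lambda_0v(\xi))$. We use the spectral gap of this chain and let $L\to\infty$. This gives
\[
|\Cov_\mu(F,F')|\leq e^{-mn/2}\|F\|_{L^2(\mu)}\|F'\|_{L^2(\mu)}
\]
whenever $F$ and $F'$ depend on the gradient on opposite sides of a vertical strip of width $n$. The bound is obtained for bounded local functions, and extends by density. By symmetry it holds for horizontal strips too.

\emph{Heights.} The covariances of the increments thus decay exponentially, and their spectral density $(H_{ij}(u))_{i,j\in\{1,2\}}$ is real-analytic. Put $a_j:=e^{iu_j}-1$. The increments sum to zero around each face, and so $a_2H_{1j}=a_1H_{2j}$. Since $H$ is Hermitian, it follows that $|a_2|^2H_{11}=|a_1|^2H_{22}$. Therefore $H_{11}$ vanishes to second order on $\{u_1=0\}$. The function $S:=H_{11}/|a_1|^2$ is then real-analytic everywhere, and $H_{ij}=a_i\bar a_jS$. For finitely supported $f$ with zero sum, this gives
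\[
\mu\Big(\big(\textstyle\sum_xf(x)\phi(x)\big)^2\Big)=(2\pi)^{-2}\displaystyle\int_{[-\pi,\pi]^2}|\hat f|^2S.
\]
Let $\bar\phi_n$ be the average of $\phi$ over $\{|x|\leq n\}$. Since $S$ is bounded, the limit $\tilde\phi(x):=\lim_n(\phi(x)-\bar\phi_n)$ exists in $L^2(\mu)$, and does not depend on where the boxes are centred. The field $\tilde\phi$ is stationary with spectral density $S$, so its covariances decay exponentially. It has the same gradient as $\phi$.

Shifting by $x$ multiplies $e^{2\pi i\tilde\phi(0)}$ by $e^{2\pi i\kappa(x_1+x_2)}$. This random variable is invariant under even shifts, and so by mixing it equals a constant $e^{2\pi i\sigma}$. This forces $\kappa=0$. Let $\nu$ be the law of the integer-valued field $\tilde\phi-\sigma$. The limit defining $\tilde\phi$ holds almost surely along a subsequence, and resampling finitely many heights does not change its value at the other vertices. Hence $\nu$ inherits the Gibbs property from $\mu$. Decreasing $m$ if necessary completes the proof.
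\end{proof}

\subsection{A comparison of two tori}\label{subsec:tori}
Write $L=2n$, and let $\Gamma_0$ be the lattice with basis $(n,n)$, $(n,-n)$. It contains $L\Z^2$ as a sublattice of index two. The following lemma holds in both phases.

\begin{lemma}\label{lem:tori}
We have $Z_{L,L}\geq e^{-C\sqrt L}Z_{\Gamma_0}^2$.
\end{lemma}

\begin{proof}
We may assume that $L$ is large. Lemma~\ref{lem:moments} gives $\E_{\Gamma_0}|k|\leq CL$. Since $g\geq0$, Markov's inequality gives $Z_{\Gamma_0}\leq CL^2Z_{\Gamma_0}(0)$. It thus suffices to prove the lemma with $Z_{\Gamma_0}(0)$ in place of $Z_{\Gamma_0}$. Put $J:=\lceil L^{1/4}\rceil$.

\emph{Case 1: $g(J,J)>64J^2$.} We find a monodromy for which Lemma~\ref{lem:cover} is effective. Lemma~\ref{lem:concave}(i) and symmetry give $g(2J,0)=g(0,2J)\geq g(J,J)$. By Lemma~\ref{lem:concave}(iii), we then have $g(l)\geq32J|l|$ whenever $|l|\geq2J$. Let $k$ maximise $2\|k\|^2-g(k)$ over $\{|k|\leq2J\}$, so that $g(k)\leq2\|k\|^2\leq16J^2$. We claim that
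\[
g(k+j)+g(k-j)-2g(k)\geq4|j|\qquad\text{for all }j.
\]
Put $h:=\max\{|k+j|,|k-j|\}\geq|j|$. If $h\leq2J$, then the left side is at least $4\|j\|^2$ by maximality. Otherwise it is at least $32Jh-32J^2\geq16Jh$. This proves the claim. Since $\sum_{j\neq0}2|j|e^{-4|j|}=16\sum_{l\geq1}l^2e^{-4l}<\frac12$, Lemma~\ref{lem:cover} gives
\[
Z_{L,L}\geq\tfrac12Z_{\Gamma_0}(k)^2\geq\tfrac12e^{-32J^2}Z_{\Gamma_0}(0)^2.
\]

\emph{Case 2: $g(J,J)\leq64J^2$.} Now a large monodromy is cheap, and it forces the curves along which we wish to reflect. Apply~\eqref{eq:pair} with $k=0$ and $j=(-J,-J)$, and sample $(\mathcal E,D)$ with probability proportional to $\omega(\mathcal E)$. Then $\phi$ and $\psi$ are independent samples from $\P^{\pm j}_{\Gamma_0}$. By Lemma~\ref{lem:moments}, their increments have uniformly exponential tails.

Given the increments $s$ and $d$ of $\phi+\psi$ and $\phi-\psi$ on an edge, the probability that $K\geq t$ is $u_s(t)/u_s(d)$, for $t\geq|d|$ of the correct parity. Log-concavity gives $u_s(t+2)\leq e^{-\delta}u_s(t)$ for $t\geq|s|+C$. So $K$ has uniformly exponential tails as well. By a union bound, with probability at least $\frac12$ we have $K_{xy}<J/2$ on every edge.

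Fix such an environment. We show that $N_{\mathcal E}(2j)\leq L^2N'_{\mathcal E}$, where $\Gamma'=L\Z^2$. A compatible $D$ with monodromy $2j$ lives on the cylinder $\Z^2/\Z(0,L)$, and $D(x+\tau)=D(x)-2J$ for $\tau:=(n,n)$. Its values at two vertices of a common face differ by less than $J$. So every path between the two ends meets $\{J/2<D<3J/2\}$, even if diagonal steps are allowed. By planar duality this set contains a ring $\alpha$.

We have $\alpha\subset U_0^+(D)$, and $D<0$ on the ring $\alpha+\tau$, which lies to its right. Let $A_0$ be the hull of the component of $\alpha$ in $U_0^+(D)$. Put $A_i:=A_0+i\tau$ and
\[
D':=(-1)^i\big(D+(2i-1)J\big)\qquad\text{on }A_i\setminus A_{i-1}.
\]
This function is twisted. It equals $D-J$ on $A_0\setminus A_{-1}$ and $-D-J$ on $A_1\setminus A_0$, and so it is compatible by Lemma~\ref{lem:hull}(ii). By Lemma~\ref{lem:hull}(iii), the set $A_0$ is the hull of the component of any vertex of $\alpha$ in $U^+_{-J}(D')$. Thus $D$ is determined by $D'$ and one vertex. Moving that vertex by $2\tau$ only adds a constant to $D$, which leaves at most $L^2$ possibilities. Finally,~\eqref{eq:twist} gives
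\[
Z_{L,L}\geq\frac{Z_{\Gamma_0}(J,J)^2}{2L^2}\geq\frac{e^{-128J^2}}{2L^2}Z_{\Gamma_0}(0)^2.\qedhere
\]
\end{proof}

\subsection{Proof of logarithmic delocalisation}\label{subsec:rough}
We work under $\P_L$, and write $Z:=Z_{L,L}$. Let $\eta(x):=\phi(x+(1,0))-\phi(x)$ and $G(x):=\E_L[\eta(0)\eta(x)]$. The increments are centred, and $G$ is even in each coordinate. For $p,q\in\frac{2\pi}L\Z$, put
\[
F_p(y):=\sum_{x_1\in\Z/L\Z}e^{-ipx_1}G(x_1,y),\qquad\hat G(p,q):=\sum_{y\in\Z/L\Z}e^{-iqy}F_p(y)\geq0.
\]
The increments along a row sum to $k_1$, and so $\hat G(0,0)=\E_Lk_1^2$. Matrix entries below refer to a real orthonormal eigenbasis of $T=T(0)$, with eigenvalues $\lambda_a$.

\begin{lemma}\label{lem:monotone}
For each $q$, the function $\hat G(p,q)$ is non-decreasing in $p\in[0,\pi]$.
\end{lemma}

\begin{proof}
Let $X_j:=\sum_ye^{-iqy}\eta(j,y)$, and let $\mathsf X$ be the matrix $T$ with the factor $X_0$ inserted. Its transpose is $-\mathsf X$. For $1\leq j\leq L-1$, this gives
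\[
\E_L[\overline{X_0}X_j]=-Z^{-1}\sum\nolimits_{a,b}|\mathsf X_{ab}|^2\lambda_a^{j-1}\lambda_b^{L-1-j}.
\]
Hence $\hat G(p,q)-\hat G(0,q)$ is the sum over $a$ and $b$ of $|\mathsf X_{ab}|^2/(LZ)$ times
\[
\sum_{j=1}^{L-1}(1-\cos pj)\lambda_a^{j-1}\lambda_b^{L-1-j}
=\frac{\lambda_b^L-\lambda_a^L}{\lambda_b^2-\lambda_a^2}\cdot\frac{(\lambda_a+\lambda_b)^2(1-\cos p)}{(\lambda_a-\lambda_b)^2+2\lambda_a\lambda_b(1-\cos p)}.
\]
The identity holds for $|\lambda_a|\neq|\lambda_b|$, by summing geometric series. The first factor is positive because $L$ is even, and the second is non-decreasing in $1-\cos p$. Monotonicity extends to $|\lambda_a|=|\lambda_b|$ by continuity.
\end{proof}

Next let $T$ act from row to row. Multiplication by $L^{-1/2}\sum_{x_1}e^{-ipx_1}\eta(x_1,0)$ is an operator $O$ on functions of a row, with $O_{ab}=O_{ba}$. For $0\leq y\leq L$, we have $F_p(y)=Z^{-1}\sum_{a,b}|O_{ab}|^2\lambda_a^y\lambda_b^{L-y}$, where terms with $\lambda_a=\lambda_b=0$ are omitted. Group $(a,b)$ with $(b,a)$, and put $t=\lambda_a/\lambda_b$ when $|\lambda_a|\leq|\lambda_b|$. This gives a positive measure $\rho_p$ on $[-1,1]$, of mass at most $F_p(0)$, such that
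\begin{equation}\label{eq:spectral}
F_p(y)=\int(t^y+t^{L-y})\,\rho_p(dt)\qquad(0\leq y\leq L).
\end{equation}
Summing over $y$, we get
\begin{equation}\label{eq:poisson}
\hat G(p,q)=\int P(t,q)\,\rho_p(dt),\qquad P(t,q):=\frac{(1-t^L)(1-t^2)}{|1-te^{iq}|^2}\in[0,2L],
\end{equation}
where $P$ is defined at $t=\pm1$ by continuity. The aim is to show that $\rho_p$ has almost no mass near $\pm1$. For this we need a representation along the diagonals.

\begin{lemma}\label{lem:diagonal}
For each $x\in\Z^2$, there is a complex measure $\sigma_x$ on $(0,\infty)$ such that
\[
G(x+(l,l))=\int s^l\,\sigma_x(ds),\qquad\int s^l\,|\sigma_x|(ds)\leq e^{C\sqrt L},
\]
for all integers $l$ with $4\leq x_1+x_2+2l\leq L-4$.
\end{lemma}

\begin{proof}
By shifting $l$, we may assume that $x_1+x_2\in\{0,1\}$. Then $2\leq l\leq n-2$. On the cylinder $\Z^2/\Z(L,-L)$, let $\Delta_j$ be the diagonal on which the coordinates sum to $j$. Its state is the vector of height differences between consecutive vertices. Let $B$ be the transfer matrix from $\Delta_0$ to $\Delta_1$. Reflection in $\Delta_1$ acts on $\Delta_0$ as translation by $(1,1)$. Under this identification, the transfer matrix from $\Delta_0$ to $\Delta_2$ is the positive semidefinite matrix $W:=BB^{\mathsf T}$.

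Since $(L,0)=n(1,1)+n(1,-1)$, we have $Z=\Tr(W^n\Pi)$. Here $\Pi$ is the unitary operator which shifts a diagonal by $n(1,-1)$, and it commutes with $W$. Let $E_x$ be the matrix $W$ with the factor $\eta(x)$ inserted. In a joint eigenbasis of $W$ and $\Pi$, with eigenvalues $d_a\geq0$ and $\epsilon_a$, we get
\[
ZG(x+(l,l))=\Tr(E_0W^{l-1}E_xW^{n-1-l}\Pi)=\sum\nolimits_{a,b}\epsilon_b(E_0)_{ba}(E_x)_{ab}\,d_a^{l-1}d_b^{n-1-l}.
\]
Only positive eigenvalues contribute. Putting $s=d_a/d_b$ defines $\sigma_x$. By the Cauchy--Schwarz inequality, the sum of the absolute values of the terms is at most
\[
\Tr(E_0W^{l-1}E_0^{\mathsf T}W^{n-1-l})^{1/2}\,\Tr(E_x^{\mathsf T}W^{l-1}E_xW^{n-1-l})^{1/2}.
\]
Let $\Gamma_1$ be the lattice spanned by $(L,-L)$ and $(n,n)$. Each of these traces is $Z_{\Gamma_1}$ times the expectation under $\P_{\Gamma_1}$ of a product of two increments. By Lemma~\ref{lem:moments}, each is at most $CZ_{\Gamma_1}$.

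The same construction on the cylinder $\Z^2/\Z(n,n)$ gives a positive semidefinite matrix $W'$ with $Z_{\Gamma_0}=\Tr(W')^n$ and $Z_{\Gamma_1}=\Tr(W')^{2n}$. Hence $Z_{\Gamma_1}\leq Z_{\Gamma_0}^2\leq e^{C\sqrt L}Z$, by Lemma~\ref{lem:tori}.
\end{proof}

\begin{lemma}\label{lem:cone}
Uniformly in $L^{-1/4}\leq p\leq2$, we have $\rho_p(\{|t|\geq e^{-p/200}\})=o(1/L)$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Let $b$ be the smallest positive even integer with $bp\geq\pi/2$. Then $bp\leq4$ and $\cos bp\leq0$. Put $h:=\lfloor L/20\rfloor$ and $N:=\lfloor h/(4b)\rfloor$, so that $N\geq pL/400-2$. We have
\begin{equation}\label{eq:filter}
|1-s^b|^N\leq4^{-N}(s^{-h}+s^{2h})\qquad\text{for all }s>0.
\end{equation}
Indeed, for $s=e^{-u}\leq1$, the left side is at most $(bu)^N\leq(bN/h)^Ne^{hu}$. For $s=e^u\geq1$, there is an additional factor $e^{bNu}\leq e^{hu}$.

Define commuting shifts by $(\tau_\pm G)(x):=G(x_1\pm1,x_2+1)$. Suppose that $x_1+x_2$ is at distance at least $L/4-1$ from $L\Z$. For large $L$, periodicity and Lemma~\ref{lem:diagonal} then represent $G(x+(l,l))$ for all $-h\leq l\leq2h$. By~\eqref{eq:filter},
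\[
|(1-\tau_+^b)^NG(x)|\leq2\cdot4^{-N}e^{C\sqrt L}.
\]
Since $G$ is even in $x_1$, the same bound holds for $\tau_-$, with $x_2-x_1$ in place of $x_1+x_2$.

Fix an even $y$ with $|y-L/4|\leq1$. For every $x_1$, at least one of $y+x_1$ and $y-x_1$ is at distance at least $L/4-1$ from $L\Z$. Moreover $\tau_-$ preserves $x_1+x_2$, and $\tau_+$ preserves $x_2-x_1$. We apply the last bound to one of the two factors below, and expand the other at a cost of $2^N$. This gives
\[
|(1-\tau_+^b)^N(1-\tau_-^b)^NG(x_1,y)|\leq2^{1-N}e^{C\sqrt L}\qquad\text{for all }x_1.
\]
Take the Fourier transform in $x_1$, and use~\eqref{eq:spectral}. The result is
\[
\int\Big(t^y|1-t^be^{ibp}|^{2N}+t^{L-y-2bN}|t^b-e^{ibp}|^{2N}\Big)\rho_p(dt)\leq2^{1-N}Le^{C\sqrt L}.
\]
All powers of $t$ here are even, and so both terms are nonnegative. Also $|1-t^be^{ibp}|\geq1$, by the choice of $b$. Therefore
\[
\rho_p(\{|t|\geq e^{-p/200}\})\leq e^{py/200}\,2^{1-N}Le^{C\sqrt L}\leq9Le^{C\sqrt L-pL/2500},
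\]
and $pL\geq L^{3/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Since $r_L\geq r_*$ and $r_*\leq\frac14$, symmetry gives
\[
\hat G(0,0)=\E_Lk_1^2\geq\tfrac12\P_L(k\neq0)\geq\frac{2r_*}{1+4r_*}\geq r_*.
\]
By Lemma~\ref{lem:cone}, for $L^{-1/4}\leq p\leq2$ we may restrict the integral in~\eqref{eq:poisson} to $|t|\leq e^{-p/200}$. The error is $o(1)$, uniformly in $p$ and $q$. For such $t$, we have $1-|t|\geq p/400$.

If $|q|\leq p$, then $|1-te^{iq}|\leq(1-t)+|q|\leq401(1-t)$, so that $P(t,q)\geq401^{-2}P(t,0)$. Together with Lemma~\ref{lem:monotone}, this gives
\begin{equation}\label{eq:lower}
\hat G(p,q)\geq401^{-2}r_*-o(1)\qquad\text{for $L^{-1/4}\leq|p|\leq1$ and $|q|\leq|p|$}.
\end{equation}

For an upper bound, note that $L^{-1}\sum_pF_p(0)=G(0)\leq C$, and choose $p'\in[1,2]$ with $F_{p'}(0)\leq C$. The kernel $P$ is bounded on $\{|t|\leq e^{-1/200}\}$, and so Lemma~\ref{lem:monotone} gives
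\begin{equation}\label{eq:upper}
\hat G(p,q)\leq\hat G(p',q)\leq C\qquad\text{for $|p|\leq1$ and all $q$}.
\end{equation}
In particular, $\E_L\|k\|^2\leq C$.

Write $\phi(x)$ as $k\cdot x/L$ plus a periodic function. By the symmetry between the two coordinates, the spectral density of the periodic part at $u=(p,q)\neq0$ is
\[
S_L(u)=\frac{\hat G(p,q)+\hat G(q,p)}{|e^{ip}-1|^2+|e^{iq}-1|^2}.
\]
For a fixed finitely supported $f$ with zero sum, the linear part is uncorrelated with the periodic part by translation invariance, and it contributes $O(L^{-2})$. Thus
\[
\Var_{\P_L}\Big(\sum_xf(x)\phi(x)\Big)=L^{-2}\sum_{u\neq0}|\hat f(u)|^2S_L(u)+o(1).
\]
By~\eqref{eq:lower}, for large $L$ we have $S_L(u)\geq c/\|u\|^2$ on $\{L^{-1/4}\leq|u|\leq1\}$, with $c>0$ absolute. By~\eqref{eq:upper}, we have $S_L(u)\leq C/\|u\|^2$ on $\{0<|u|\leq1\}$. The other frequencies contribute at most $C(\sum_x|f(x)|)^2$, because $L^{-2}\sum_u\hat G(u)=G(0)\leq C$.

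Lemma~\ref{lem:moments} lets us pass to the limit along the subsequence which defines $\mu$. Writing $I(f)$ for the integral in~\eqref{eq:gff}, we obtain
\[
\frac c{4\pi^2}\,I(f)\leq\Var_\mu\Big(\sum_xf(x)\phi(x)\Big)\leq C\,I(f)+C\Big(\sum_x|f(x)|\Big)^2.
\]
This proves~\eqref{eq:gff}. For $f=1_{\{y\}}-1_{\{x\}}$ with $|y-x|\geq2$, the integral $I(f)$ lies between two absolute positive multiples of $\log|y-x|$. This proves~\eqref{eq:log}, and with it Theorem~\ref{thm:main}.
\end{proof}

\end{document}
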